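\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\ahom}{\bar{\mathbf{a}}}
\newcommand{\shom}{\bar{\mathbf{s}}}
\newcommand{\Ahom}{\overline{\mathbf{A}}}
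\newcommand{\F}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\cub}{{\boxdot}}
\newcommand{\uL}{\underline{L}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\tr}{trace}
\DeclareMathOperator{\diag}{diag}

\title{The homogenization length scale of parabolic equations\\ in high contrast}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a logarithm, how the homogenization length scale of a
divergence-form parabolic equation depends on the ellipticity constants
$\lambda\le\Lambda$ when the coefficients have unit range of dependence in
time. No mixing in space is assumed. For the Cauchy problem the worst-case
scale is $(\Lambda/\lambda)^{1/2}(1+\Lambda\lambda)^{1/4}$, and for
$\Lambda\le1$ the upper and lower bounds agree up to a constant. We also prove
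that the coarse-grained matrices converge above an explicit polynomial scale,
which replaces the bound $\exp(C\log^2(1+\Lambda/\lambda))$ of~\cite{Lau}.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and informal statement of results}

We study the Cauchy problem
\begin{equation}\label{e.pde}
\partial_tu-\nabla\cdot\ba\nabla u=0\quad\text{in }(0,\infty)\times\R^d,
\qquad u(0,\cdot)=f,
\end{equation}
where $\ba(t,x)$ is a stationary random field with ellipticity constants
$0<\lambda\le\Lambda$. If $f$ varies slowly, then $u$ is close to the solution of
\begin{equation}\label{e.hom}
\partial_t\bar u-\nabla\cdot\ahom\nabla\bar u=0\quad\text{in }(0,\infty)\times\R^d,
\qquad \bar u(0,\cdot)=f,
\end{equation}
for a constant deterministic matrix $\ahom$. The homogenization length scale is
the wavelength that $f$ must have for the relative error to fall below a given
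tolerance. Our subject is its dependence on $\lambda$ and on the contrast
$\Pi:=\Lambda/\lambda$.

At fixed contrast, an algebraic rate of convergence was proved by Armstrong,
Bordas and Mourrat~\cite{ABM} for fields with unit range of dependence in space
and time. Stationary correctors and sharp rates have been obtained by Geng and
Xu~\cite{GX}, and fields which are periodic in space and mixing in time were
studied in~\cite{KPP}. For elliptic equations in high contrast, Armstrong and
Kuusi~\cite{AK} bounded the length scale by $\exp(C\log^2(1+\Pi))$.
Lau~\cite{Lau} extended their coarse-graining theory to time-dependent fields
and, under unit range of dependence in space and time, bounded the length scale
by a power of
\begin{equation}\label{e.lau}
\exp\bigl(C\log^2(1+\Pi)\bigr)+C\sqrt\lambda\,.
\end{equation}
The expected power law is stated as an open problem after
\cite[Corollary~1.2]{Lau}. Armstrong, Kuusi and Loher~\cite{AKL} have since
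proved a bound $C(2+\Pi)^C$ for elliptic equations, with an unspecified exponent
depending on the dimension. As far as we know,~\eqref{e.lau} has remained the
best bound in the parabolic case.

We prove the power law and find the exponents. Assuming only unit range of
dependence in \emph{time}, the length scale of~\eqref{e.pde} is at most
\begin{equation}\label{e.informal}
\Pi^{1/2}+\Pi^{3/4}\sqrt\lambda
\end{equation}
times $C(1+\log\Pi)^{1/2}$, and in every dimension $d\ge2$ there are fields for
which it is at least a constant times~\eqref{e.informal}. The first term is
attained by a steady shear flow. The second is attained by a flow which forgets
its own state in unit time, but traps a particle for a time of order $\Pi^{1/2}$.

\subsection{Basic assumptions}

Let $\ba:\R\times\R^d\to\R^{d\times d}$ be a measurable random field with law
$\PP$, symmetric part $\bs$ and skew-symmetric part $\bk$. We write
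$\F(I\times U)$ for the $\sigma$-field generated by $\ba|_{I\times U}$, and set
$\F_{\le t}:=\F((-\infty,t)\times\R^d)$ and $\F_{\ge t}:=\F((t,\infty)\times\R^d)$.
\begin{enumerate}[label=(P\arabic*)]
\item \emph{Stationarity.} The law $\PP$ is invariant under translations by
$\Z\times\Z^d$.
\item \emph{Uniform ellipticity.} Almost surely, $\bs\ge\lambda\mathrm I_d$ and
$\bs+\bk^t\bs^{-1}\bk\le\Lambda\mathrm I_d$.
\item \emph{Unit range of dependence in time.} For every $t$, the
$\sigma$-fields $\F_{\le t}$ and $\F_{\ge t+1}$ are independent.
\end{enumerate}
These are the hypotheses of \cite[Corollary~1.2]{Lau} with the independence in
space removed. A range $T\in\N$ reduces to~(P3) by passing to $T\ba(Tt,x)$, which
multiplies $\lambda$ and $\Lambda$ by $T$. The assumptions are preserved by the
time reversal $\ba\mapsto\ba^t(-t,x)$. Since
$\bs+\bk^t\bs^{-1}\bk=\ba^t\bs^{-1}\ba=\ba\bs^{-1}\ba^t$, assumption (P2) says that
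\begin{equation}\label{e.ell}
\lambda^{1/2}|p|\le|\bs^{1/2}p|
\quad\text{and}\quad
\max\{|\ba p|,|\ba^tp|\}\le\Lambda^{1/2}|\bs^{1/2}p|\qquad\forall p\in\mathbb C^d.
\end{equation}
Throughout, $C$ and $c$ are positive constants depending only on $d$. The matrix
$\ahom$ is the usual one, defined through the correctors in
Proposition~\ref{p.corr}, and $\shom$ is its symmetric part.

\subsection{Main results}

Define
\begin{equation}\label{e.scales}
\kappa:=(\Lambda\lambda)^{1/2},\qquad
L_0:=\Pi^{1/2}(1+\kappa)^{1/2},\qquad
L_1:=\Pi^{1/2}(1+\Lambda)^{1/2}.
\end{equation}
The scale $L_0$ is comparable to~\eqref{e.informal}, and
$1\le L_0\le L_1\le\Pi^{1/4}L_0$.

\begin{theorem}[Homogenization of the Cauchy problem]\label{t.main}
Assume \textup{(P1)--(P3)}. For every $f\in H^1(\R^d)$, the solutions
of~\eqref{e.pde} and~\eqref{e.hom} satisfy
\begin{align}
\sup_{t\ge0}\E\|u(t)-\bar u(t)\|_{L^2(\R^d)}^2
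&\le CL_0(1+\log\Pi)^{1/2}\,\|f\|_{L^2(\R^d)}\|\nabla f\|_{L^2(\R^d)},\label{e.main0}\\
\sup_{t\ge0}\E\|u(t)-\bar u(t)\|_{L^2(\R^d)}^2
&\le CL_1^2\,\|\nabla f\|_{L^2(\R^d)}^2.\label{e.main1}
\end{align}
\end{theorem}

\begin{theorem}[Optimality]\label{t.lower}
Let $d\ge2$ and $\Pi\ge C$. There is a field satisfying \textup{(P1)--(P3)} such
that, for every $r\ge L_0$, some $f\neq0$ with
$\|\nabla f\|_{L^2}\le r^{-1}\|f\|_{L^2}$ satisfies
\[
\sup_{t\ge0}\E\|u(t)-\bar u(t)\|_{L^2(\R^d)}^2\ge c\,(L_0/r)^2\|f\|_{L^2(\R^d)}^2.
\]
If $\Lambda\lambda\le1$, the field can be taken deterministic, periodic and
independent of time.
\end{theorem}

At a fixed small tolerance, the worst-case length scale therefore lies between
$cL_0$ and $CL_0(1+\log\Pi)^{1/2}$. The optimal power of the contrast is $1/2$
when $\Lambda$ is held fixed and $3/4$ when $\lambda$ is held fixed. If
$\Lambda\le1$, then $L_0$ and $L_1$ are both comparable to $\Pi^{1/2}$,
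and~\eqref{e.main1} is sharp up to a constant in both the contrast and the
wavelength.

The main theorem of~\cite{Lau} concerns the coarse-grained matrices $\bA(V)$ of
space-time cylinders $V$ and the renormalized ellipticity ratio $\Theta_n$. We
recall these in Section~\ref{ss.def}, together with the matrix $\Ahom$ associated
with $\ahom$. Fix $\vartheta\in\{9^j:j\in\Z\}$ and let
\[
\cub_n:=\Bigl(-\frac{9^n}{2\vartheta},\frac{9^n}{2\vartheta}\Bigr)
\times\Bigl(-\frac{3^n}2,\frac{3^n}2\Bigr)^d,
\qquad \mathcal Z_n:=\vartheta^{-1}9^n\Z\times3^n\Z^d.
\]
Theorem~1.1 of~\cite{Lau} uses $\vartheta=1$, and Corollary~1.2 there uses the
diffusive scaling $\vartheta\approx\lambda$.

\begin{theorem}[Convergence of the coarse-grained matrices]\label{t.cg}
Assume \textup{(P1)--(P3)}, and let
\begin{equation}\label{e.L}
L:=C\,\Pi\,(1+\Pi\kappa)^{1/2}(1+\vartheta/\kappa)^{1/2}.
\end{equation}
\begin{itemize}
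\item \textbf{Convergence of the means.} If $3^n\ge L$, then
\begin{equation}\label{e.means}
\Ahom\le\E\bA(\cub_n)\le(1+L3^{-n})\Ahom
\quad\text{and}\quad\Theta_n-1\le3L3^{-n}.
\end{equation}
\item \textbf{Quenched convergence.} There is a random scale $\X$ with
$\PP[\X>t\,\Pi L]\le C\exp(-ct^{2/3})$ for $t\ge1$ such that, whenever
$3^m\ge\X$,
\begin{equation}\label{e.quenched}
\bA(z+\cub_k)\le\Bigl(1+3^{\frac34(m-k)}\bigl(\X3^{-m}\bigr)^{1/3}\Bigr)\Ahom
\qquad\forall k\le m,\ z\in\mathcal Z_k\cap\cub_m.
\end{equation}
If $d\ge2$ and $\ba$ also has unit range of dependence in space, then $t^{2/3}$
can be replaced by $t^2$.
\end{itemize}
\end{theorem}

In the diffusive scaling, $L$ is comparable to $\Pi+\Pi^{7/4}\sqrt\lambda$. The
rate $3^{-n}$ in~\eqref{e.means} also improves on the small power of $3^{-n}$
in~\cite{Lau}. The diagonal blocks of~\eqref{e.quenched} are the bounds on
$\mathbf b$ and $\bs_*^{-1}$ stated there. Because $\bA(V)\le4\Pi\Ahom$ always,
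the exponents $3/4$ and $1/3$ may be multiplied by any $\sigma\in(0,1]$, at the
cost of multiplying $\X$ by $(4\Pi)^{3/\sigma}$. As in~\cite{Lau}, the quenched
bound controls the Dirichlet problem. Underlined norms are volume-normalized.

\begin{corollary}[Homogenization of the Dirichlet problem]\label{c.dir}
Take $\lambda\le\vartheta<9\lambda$ and $3^m\ge\X$. Let $u$ be a finite-energy
solution of $\partial_tu=\nabla\cdot\ba\nabla u$ in $\cub_m$, and let $\bar u$
solve the homogenized equation with the same data on the parabolic boundary. Then
\[
3^{-m}\|u-\bar u\|_{\uL^2(\cub_m)}
\le C\Pi\bigl(\X3^{-m}\bigr)^{1/9}\lambda^{-1/2}\|\bs^{1/2}\nabla u\|_{\uL^2(\cub_m)}.
\]
\end{corollary}

Several questions remain open. We do not know whether the logarithm
in~\eqref{e.main0} is needed, and we do not claim that the powers of $\Pi$ in
Theorem~\ref{t.cg} are optimal. For $\Lambda\lambda>1$ the example in
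Theorem~\ref{t.lower} is not mixing in space. Among fields with unit range in both
space and time, our lower bound in that regime is smaller than $L_0$ by a factor
of at most $C\Pi^{1/4}$; see Remark~\ref{r.space}. Finally, we do not treat the
degenerate or weakly mixing fields allowed in \cite[Theorem~1.1]{Lau}. In
particular, (P3) excludes time-independent random fields, so our results do not
imply those of~\cite{AKL}.

\subsection{Outline of the paper}

The proofs do not iterate over length scales. Section~\ref{s.poincare} reduces
the problem to plane-wave data, as in the Bloch-wave method for periodic
operators~\cite{BS}. There we show that independence in time yields a Poincar\'e
inequality for solutions, which produces correctors and the scale $L_1$. In
Section~\ref{s.cauchy} we reach the scale $L_0$. We cut short gaps out of the time
axis, as in Bernstein's block method, and bound the variance of the resulting
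product of independent Markov operators by the growth of entropy. Martingale
decompositions of the quenched mean are standard for walks in space-time
independent environments~\cite{RS}. The entropy inequalities are those of
Nash~\cite{Nash}, which T\'oth~\cite{Toth} used for doubly stochastic
environments. Section~\ref{s.cg} treats the coarse-grained matrices,
Section~\ref{s.lower} contains the examples, and Appendix~\ref{a.ineq} collects
two deterministic inequalities.

\section{Correctors and a Poincar\'e inequality for solutions}\label{s.poincare}

\subsection{Plane waves}

Write $e_\xi(x):=e^{i\xi\cdot x}$ and $\langle v\rangle:=\E\int_{[0,1)^d}v$. Let
$\HH_\xi$ be the Hilbert space of complex random fields with
\[
v(x+z,\ba)=e^{i\xi\cdot z}\,v\bigl(x,\ba(\cdot,\cdot+z)\bigr)\qquad\forall z\in\Z^d,
\]
with inner product $(v,w):=\langle\bar vw\rangle$ and norm $\|\cdot\|$. By (P1),
we may integrate by parts in this inner product, and integer shifts of $\ba$ in
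time act unitarily on $\HH_\xi$.

Elements of $\HH_\xi$ belong almost surely to $X:=L^2(\R^d,e^{-|x|}dx)$, in which
the Cauchy problem is well posed by the weighted energy estimate. Let $S(t,r)$ be
the solution operator from time $r$ to time $t$. It is
$\F((r,t)\times\R^d)$-measurable, and its adjoint $S^*(t,r)$ is the solution
operator of the backward equation $-\partial_r\psi=\nabla\cdot\ba^t\nabla\psi$.
Both are Markov operators with Gaussian kernel bounds~\cite{Aronson}, which we use
only qualitatively. A solution $v(t)\in\HH_\xi$ satisfies
$\frac{d}{dt}\|v\|^2=-2\|\bs^{1/2}\nabla v\|^2$.

Translations in $x$ form a strongly continuous unitary group on $\HH_\xi$. By the
spectral theorem, $\nabla$ acts as multiplication by $i\omega$, where
$\omega\in\R^d$ is the spectral variable. Set
\[
R:=(1+\Lambda)^{1/2},\qquad
\tau_0:=\lambda^{-1}+\Pi^{1/2},\qquad\tau_1:=\lambda^{-1}+\Pi,
\]
so that $L_j^2=\Lambda\tau_j$. Let $\sP$ be the spectral projection onto
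$\{|\omega|\le R^{-1}\}$. It commutes with $\E$ and with
$\E_n:=\E[\,\cdot\mid\F_{\le n}]$. A deterministic element of $\HH_\xi$ has
spectrum in $\xi+2\pi\Z^d$, and hence $\sP\E v=(e_\xi,v)e_\xi$ when
$|\xi|\le R^{-1}$.

For $|\xi|\le1$ we define
\[
u^\xi(t):=S(t,0)e_\xi,\qquad m(t):=(e_\xi,u^\xi(t)),\qquad
W(t):=\|u^\xi(t)-m(t)e_\xi\|.
\]
Thus $W(t)$ is the distance from $u^\xi(t)$ to the line $\mathbb Ce_\xi$, and
$|m|^2+W^2=\|u^\xi\|^2\le1$. Suppose that the unitary Fourier transform $\hat f$
is supported in the unit ball. Writing $u$ as a superposition of the $u^\xi$, and
using (P1) and Parseval's identity for the sum over unit cells, we get
\begin{equation}\label{e.bloch}
\E\|u(t)-\bar u(t)\|_{L^2(\R^d)}^2
=\int|\hat f(\xi)|^2\Bigl(W(t)^2+\bigl|m(t)-e^{-t\,\xi\cdot\shom\xi}\bigr|^2\Bigr)\,d\xi .
\end{equation}
The goal of this section is the following proposition.

\begin{proposition}\label{p.corr}
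We have $\sup_{t\ge0}W(t)\le CL_1|\xi|$. Moreover, there are real correctors
$\phi_p(t)\in\HH_0$, defined for $t\in\R$ and linear in $p\in\R^d$, which are
$\Z$-stationary in time and satisfy
\[
\partial_t\phi_p=\nabla\cdot\bg_p,\qquad \bg_p:=\ba(p+\nabla\phi_p),\qquad
\langle\phi_p(t)\rangle=0,\qquad\phi_p(t)\text{ is }\F_{\le t}\text{-measurable}.
\]
With $\ahom p:=\int_0^1\langle\bg_p\rangle\,dt$, we have
\begin{equation}\label{e.corr}
\int_0^1\|\bs^{1/2}(p+\nabla\phi_p)\|^2\,dt=p\cdot\shom p
\quad\text{and}\quad
\int_0^1\|\phi_p\|^2\,dt\le C\tau_1\,p\cdot\shom p.
\end{equation}
\end{proposition}

\subsection{The Poincar\'e inequality}

The first lemma says that, for slowly varying data which depend only on the past,
it suffices to test the future evolution on plane waves.

\begin{lemma}\label{l.trace}
Let $h_1,\dots,h_N\in\HH_\xi$ be $\F_{\le n}$-measurable with $\sP h_j=h_j$. Let
$A_1,\dots,A_N$ be $\F_{\ge n+1}$-measurable, uniformly bounded linear maps from
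$X$ to a fixed Hilbert space $Y$. Then
\[
\E\Bigl\|\sum_jA_jh_j\Bigr\|_Y^2
\le\Bigl(\sum_j\|h_j\|^2\Bigr)\sup_{|\omega|\le1}\sum_j\E\|A_je_\omega\|_Y^2 .
\]
\end{lemma}

\begin{proof}
The function $z\mapsto\E[\overline{h_j(y+z)}h_l(x+z)]$ is $\Z^d$-periodic and has
Fourier spectrum in the ball of radius $2$. It is therefore constant, and equal to
its average over a unit cell. By the spectral theorem,
\[
\E\bigl[\overline{h_j(y)}h_l(x)\bigr]=\int e^{i\omega\cdot(x-y)}\,d\sigma_{jl}(\omega),
\]
where $(\sigma_{jl})$ is a nonnegative matrix-valued measure on the closed unit
ball whose trace has mass $\sum_j\|h_j\|^2$. By (P3), the left side of the claimed
inequality equals $\int\sum_{j,l}\E(A_je_\omega,A_le_\omega)_Y\,d\sigma_{jl}(\omega)$.
The Gram matrix in the integrand is nonnegative, so its norm is at most its trace.
\end{proof}

We consider two cases together: either $v=u^\xi$ with $|\xi|\le R^{-1}$ and $p=0$,
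or $\xi=0$, $p\in\R^d$ and $v(0)=0$. In both cases $v(t)\in\HH_\xi$ has
deterministic initial data and solves
\[
\partial_tv=\nabla\cdot\bg\quad\text{for }t>0,\qquad \bg:=\ba(p+\nabla v).
\]
Write $\En:=\|\bs^{1/2}(p+\nabla v)\|^2$. Since $\langle\nabla v\rangle=0$ in the
second case,~\eqref{e.ell} gives
\begin{equation}\label{e.basic}
\|\nabla v\|^2\le\lambda^{-1}\En\quad\text{and}\quad\|\bg\|^2\le\Lambda\En.
\end{equation}

\begin{lemma}[Poincar\'e inequality for solutions]\label{l.poincare}
For every $N\in\N$,
\[
\int_0^N\|v-\sP\E v\|^2\,dt\le C\tau_1\int_0^N\En\,dt .
\]
\end{lemma}

\begin{proof}
We have $\|(1-\sP)v\|^2\le R^2\|\nabla v\|^2\le\tau_1\En$, so it remains to
estimate $\sP(v-\E v)$. Extend $v(t)=v(0)$ and $\bg(t)=0$ to $t<0$. Since
$\E_{-1}v(t)=\E v(t)$ by (P3), we have the orthogonal decomposition
\[
\sP(v(t)-\E v(t))=\sum_{n\ge0}D_n(t),\qquad D_n(t):=\sP(\E_n-\E_{n-1})v(t).
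\]
Put $G_n(r):=\int_{n-1}^r\bg\,dt$, so that $v(r)=v(n-1)+\nabla\cdot G_n(r)$.

\emph{Step 1: Nearby times.} If $t\le n-1$, then $D_n(t)=0$. If $n-1<t<n+2$, then
$D_n(t)=\sP(\E_n-\E_{n-1})\nabla\cdot G_n(t)$, and so
\begin{equation}\label{e.near}
\|D_n(t)\|^2\le3R^{-2}\int_{n-1}^t\|\bg\|^2\le\frac3\lambda\int_{n-1}^t\|\bg\|^2.
\end{equation}

\emph{Step 2: Later times.} Fix $\theta\in[0,1)$, and suppose that
$\mathcal T:=(\theta+\Z)\cap[n+2,N]$ is nonempty. For $t\in\mathcal T$ and
$r\in(n+1,n+2)$, the field $v(t)-S(t,r)\nabla\cdot G_n(r)$ is the solution started
at time $r$ from $v(n-1)$. It is measurable with respect to
$\F_{\le n-1}\vee\F_{\ge n+1}$, so by (P3) it is annihilated by $\E_n-\E_{n-1}$.
Since $\sP(\E_n-\E_{n-1})$ is an orthogonal projection,
\[
\sum_{t\in\mathcal T}\|D_n(t)\|^2
=-\int_{n+1}^{n+2}\Bigl(\sum_{t\in\mathcal T}\nabla S^*(t,r)D_n(t),\,G_n(r)\Bigr)\,dr .
\]
We apply Lemma~\ref{l.trace} with $h_t=D_n(t)$ and $A_th=\nabla S^*(t,\cdot)h$,
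viewed in $L^2((n+1,n+2)\times[0,1)^d)$. Translating the term with index $t$ by the
integer time $\theta-t$ makes the intervals of integration disjoint. Hence, by the
energy identity,
\[
\sum_{t\in\mathcal T}\int_{n+1}^{n+2}\|\nabla S^*(t,r)e_\omega\|^2\,dr
\le\int_{-\infty}^\theta\|\nabla S^*(\theta,r)e_\omega\|^2\,dr\le\frac1{2\lambda}.
\]
The Cauchy--Schwarz inequality now gives
\[
\sum_{t\in\mathcal T}\|D_n(t)\|^2\le\frac1{2\lambda}\int_{n+1}^{n+2}\|G_n(r)\|^2\,dr
\le\frac3{2\lambda}\int_{n-1}^{n+2}\|\bg\|^2 .
\]
Integrate in $\theta$, add the contribution of~\eqref{e.near}, and sum over $n$.
The result is at most $C\lambda^{-1}\int_0^N\|\bg\|^2\le C\Pi\int_0^N\En$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.corr}]
\emph{Step 1: Bounds which are uniform in time.} Since $W\le1$ and $L_1\ge R$, we
may assume that $|\xi|\le R^{-1}$. In the two cases above, let
$Y:=\|v-\sP\E v\|$ and $b:=|\xi|+|p|$. In the first case $Y=W$, and
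\begin{equation}\label{e.mprime}
|m'|=|(\nabla e_\xi,\bg)|\le|\xi|(\Lambda\En)^{1/2},\qquad (|m|^2+W^2)'=-2\En .
\end{equation}
In the second case $Y=\|v\|$ and $(Y^2)'=-2\En+2\langle p\cdot\bg\rangle$. In both
cases it follows that
\begin{equation}\label{e.diff}
(Y^2)'\le-\En+\Lambda b^2 .
\end{equation}
(For $W$, this does not use $|\xi|\le R^{-1}$.) Thus $\int_0^N\En\le\Lambda b^2N$.
By~\eqref{e.diff} and Lemma~\ref{l.poincare},
\[
\sum_{n=1}^NY(n)^2\le\int_0^NY^2+\Lambda b^2N\le CL_1^2b^2N .
\]
The sequence $Y(n)$ is subadditive. Indeed, for $N\ge n$, the field $v(N)$ is the
sum of $S(N,n)(v(n)-\sP\E v(n))$, which has norm at most $Y(n)$, and a
time-translate of $v(N-n)$, the latter multiplied by $m(n)$ in the first case.
Averaging $Y(N)\le Y(n)+Y(N-n)$ over $0\le n\le N$ gives $Y(N)\le CL_1b$.
Inequality~\eqref{e.diff} extends this to all times.

\emph{Step 2: The correctors.} Let $\phi^{(j)}$ be the solution of the corrector
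equation which starts from zero at time $-j$, and let
$\Phi_N:=N^{-1}\sum_{j=N+1}^{2N}\phi^{(j)}$. By Step~1 and~\eqref{e.diff}, both
$\Phi_N$ and $\nabla\Phi_N$ are bounded in $L^2_{\rm loc}(\R;\HH_0)$. Moreover,
$\Phi_N$ differs from its stationary translate by one unit of time by $O(1/N)$. A
weak limit along a subsequence, taken for $p$ in a basis, defines $\phi_p$ with
the stated qualitative properties. Testing the equation with $\phi_p$ over one
period gives the identity in~\eqref{e.corr}.

The difference $\phi^{(0)}-\phi_p$ solves the homogeneous equation, so its
gradient belongs to $L^2((0,\infty);\HH_0)$. Hence, for $v=\phi^{(0)}$, we have
$N^{-1}\int_0^N\En\to p\cdot\shom p$. Since
$\int_0^1\|\Phi_N\|^2\le N^{-1}\int_0^{2N+1}\|\phi^{(0)}\|^2$,
Lemma~\ref{l.poincare} gives the inequality in~\eqref{e.corr}.
\end{proof}

By~\eqref{e.corr} and Jensen's inequality, $\ahom$ satisfies (P2). Time reversal
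gives adjoint correctors $\phi^*_q$, for which $\phi_q^*(t)$ is
$\F_{\ge t}$-measurable and
\[
-\partial_t\phi_q^*=\nabla\cdot\bg_q^*,\qquad\bg_q^*:=\ba^t(q+\nabla\phi_q^*).
\]
Integrating
$\frac d{dt}\langle\phi_p\phi_q^*\rangle=\langle q\cdot\bg_p\rangle-\langle p\cdot\bg_q^*\rangle$
over a period shows that $\int_0^1\langle\bg_q^*\rangle\,dt=\ahom^tq$. In
particular, the adjoint correctors also satisfy~\eqref{e.corr}.

\section{Homogenization of the Cauchy problem}\label{s.cauchy}

In this section we fix $\xi\ne0$ and write $u:=u^\xi$ and
\[
\delta:=L_0|\xi|,\qquad\mu:=\xi\cdot\shom\xi,\qquad\En:=\|\bs^{1/2}\nabla u\|^2 .
\]
Note that $\int_0^\infty\En\le\frac12$ and
$\lambda|\xi|^2\le\mu\le\Lambda|\xi|^2\le\delta^2$. We estimate the two terms
in~\eqref{e.bloch} separately.

\begin{proposition}[The mean]\label{p.mean}
If $|\xi|\le1$, then $\sup_{t\ge0}|m(t)-e^{-\mu t}|\le C\delta$.
\end{proposition}

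\begin{proposition}[The fluctuation]\label{p.fluct}
If $|\xi|\le1$, then $\sup_{t\ge0}W(t)^2\le C\delta(1+\log\Pi)^{1/2}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Split $f$ into its parts with frequencies $|\xi|\le1$ and $|\xi|>1$. Both
equations contract $L^2$ and $L_0,L_1\ge1$, so the second part contributes at most
the right side of~\eqref{e.main0} or of~\eqref{e.main1}. For the first part we
use~\eqref{e.bloch}. By Proposition~\ref{p.mean},
$|m-e^{-\mu t}|^2\le C\min\{\delta,\delta^2\}$. Then Proposition~\ref{p.corr}
gives~\eqref{e.main1}. Proposition~\ref{p.fluct} gives~\eqref{e.main0}, because
$\int|\xi||\hat f|^2\le\|f\|_{L^2}\|\nabla f\|_{L^2}$.
\end{proof}

\subsection{The mean}

We test the equation against an adjoint corrector. Each error term then pairs a
function of the past with a function of the future, and can be decoupled by a
shift in time.

\begin{proof}[Proof of Proposition~\ref{p.mean}]
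We may assume that $\delta\le1$. Write $\phi^*:=\phi^*_\xi$, $\bg^*:=\bg^*_\xi$ and
$v:=e_{-\xi}u\in\HH_0$, so that $m=\langle v\rangle$.

\emph{Step 1: Decoupling.} Any solution of $\partial_tw=\nabla\cdot\bg$ satisfies,
after one integration by parts,
\[
\|w(t)-w(t-2)\|^2\le\bigl(\|\nabla w(t)\|+\|\nabla w(t-2)\|\bigr)\int_{t-2}^t\|\bg\| .
\]
Define $\beta(t):=2$ for $t<2$, and
\begin{align*}
\beta(t)&:=\|u(t)-u(t-2)\|+\|\nabla u(t-2)\|\quad\text{for }t\ge2,\\
\beta_*(t)&:=\|\phi^*(t)-\phi^*(t+2)\|+\|\nabla\phi^*(t+2)\|\quad\text{for }t\in\R.
\end{align*}
The functions $\beta_*$ and $\|\bg^*\|$ are $1$-periodic. The previous inequality,
\eqref{e.basic} and~\eqref{e.corr} give
\begin{equation}\label{e.beta}
\int_0^\infty\beta^2\le C\tau_0,\qquad\int_0^1\beta_*^2\le C\tau_0\mu,\qquad
\int_0^1\|\bg^*\|^2\le\Lambda\mu .
\end{equation}
We claim that, for $F\in\HH_0$ and almost every $t>0$,
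\begin{align}
|\langle v(t)F\rangle|&\le\beta(t)\|F\|
&&\text{if $F$ is $\F_{\ge t-1}$-measurable and }\langle F\rangle=0,\label{e.dec1}\\
|\langle\phi^*(t)F\rangle|&\le\beta_*(t)\|F\|
&&\text{if $F$ is $\F_{\le t+1}$-measurable}.\label{e.dec2}
\end{align}
The first bound is trivial for $t<2$. For $t\ge2$, replace $v(t)$ by $v(t-2)$,
which is independent of $F$. Then
$\langle v(t-2)F\rangle=\langle(\E v(t-2)-m(t-2))\,\E F\rangle$. Also
$\|\E v-m\|\le\|\nabla u\|$, because $|\xi+2\pi z|\ge1$ for
$z\in\Z^d\setminus\{0\}$. This proves~\eqref{e.dec1}. The proof of~\eqref{e.dec2}
is the same, using $\|\E\phi^*\|\le\|\nabla\phi^*\|$.

\emph{Step 2: A differential equation.} Let $\psi:=e_{-\xi}(1-i\phi^*)$ and
$Z:=\langle u\psi\rangle=m-i\langle v\phi^*\rangle$. We have
\[
\nabla\psi=-e_{-\xi}\bigl(i(\xi+\nabla\phi^*)+\xi\phi^*\bigr)
\quad\text{and}\quad\partial_t\psi=ie_{-\xi}\nabla\cdot\bg^* .
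\]
In $Z'=-\langle\nabla\psi\cdot\ba\nabla u\rangle+\langle u\,\partial_t\psi\rangle$,
the two terms containing $\bg^*\cdot\nabla u$ cancel. This leaves
$Z'=-\langle v\,\xi\cdot\bg^*\rangle+\langle\phi^*e_{-\xi}\,\xi\cdot\ba\nabla u\rangle$.
With $\gamma(t):=\langle\xi\cdot\bg^*(t)\rangle$, we obtain $Z(0)=1$ and
\[
Z'+\gamma Z=\mathcal R:=-\langle v(\xi\cdot\bg^*-\gamma)\rangle
+\langle\phi^*e_{-\xi}\,\xi\cdot\ba\nabla u\rangle-i\gamma\langle v\phi^*\rangle .
\]
By~\eqref{e.dec1} and~\eqref{e.dec2},
\[
|\mathcal R|\le|\xi|\,\|\bg^*\|\,(\beta+\beta_*)+|\xi|\,\beta_*(\Lambda\En)^{1/2}.
\]
Since $\mu\le1$, every $1$-periodic $F\ge0$ satisfies
$\int_0^te^{-\mu(t-r)}F(r)\,dr\le C\mu^{-1}\int_0^1F$. Therefore~\eqref{e.beta}
and the Cauchy--Schwarz inequality give
\[
\int_0^te^{-\mu(t-r)}|\mathcal R(r)|\,dr\le C|\xi|(\Lambda\tau_0)^{1/2}=C\delta .
\]
The function $\gamma$ is $1$-periodic with mean $\mu$, and
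$\int_0^1|\gamma|\le\Lambda|\xi|^2$. Hence $|\int_0^t\gamma-\mu t|\le2\delta^2$, and
Duhamel's formula yields $|Z(t)-e^{-\mu t}|\le C\delta$ for all $t$.

By~\eqref{e.dec2} and~\eqref{e.beta}, every unit interval contains a time at which
$|Z-m|\le\beta_*\le C\delta$. On a unit interval, $m$ and $e^{-\mu t}$ vary by at
most $\delta$, by~\eqref{e.mprime}. The proposition follows.
\end{proof}

\subsection{The fluctuation}

Let $G:=\lceil\kappa^{-1}\rceil$ and $\rho:=(\kappa G)^{1/2}\ge1$, and note that
\begin{equation}\label{e.G}
\tfrac12\tau_0\le\Pi^{1/2}G\le\tau_0 .
\end{equation}
Fix an even Schwartz probability density $\zeta$ whose Fourier transform is
supported in the unit ball. Let $\sM$ be convolution with
$\rho^{-d}\zeta(\cdot/\rho)$. By Lemma~\ref{l.gap}, replacing the evolution over a
time interval of length $G$ by $\sM$ costs only $C\Pi^{1/2}$ times the energy
dissipated in that interval. This is the source of the exponent $3/4$.

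\begin{proof}[Proof of Proposition~\ref{p.fluct}]
Let $K\ge2$ be an integer, chosen in Step~4, and let $M:=KG$.

\emph{Step 1: Cutting out gaps.} For some $r_0\in\{0,G,\dots,(K-1)G\}$, the
intervals $[r_j,t_j]$, where $r_j:=r_0+jM$ and $t_j:=r_j+G$, satisfy
$\sum_{j\ge0}\int_{r_j}^{t_j}\En\le K^{-1}$. By (P3), the operators
$P_j:=S(r_j,t_{j-1})$, $j\ge1$, are independent. Define
\[
\tilde u_0:=\sM e_\xi,\qquad\tilde u_j:=\sM P_j\tilde u_{j-1}.
\]
We have
$\frac d{dt}\|u-e_\xi\|^2=-2\En+2\operatorname{Re}(\nabla e_\xi,\ba\nabla u)\le\Lambda|\xi|^2$.
Since each $P_j$ is a contraction, Lemma~\ref{l.gap} gives
\begin{equation}\label{e.compare}
\|u(t_n)-\tilde u_n\|^2\le\Lambda M|\xi|^2+C\Pi^{1/2}K^{-1}\qquad\forall n\ge0 .
\end{equation}
The mean $\E\tilde u_j$ is a deterministic element of $\HH_\xi$ with spectrum in
the unit ball. Hence $\E\tilde u_j=c_je_\xi$ with $|c_j|\le1$.

\emph{Step 2: A martingale.} Fix $n\ge1$ and $x\in\R^d$. Define probability
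densities by
\[
q_n:=\sM\delta_x,\qquad p_{j-1}:=P_j^*q_j,\qquad q_{j-1}:=\sM p_{j-1}
\qquad(1\le j\le n),
\]
where $\delta_x$ is the Dirac mass. Both $p_j$ and $q_j$ depend only on
$P_{j+1},\dots,P_n$, and $\tilde u_n(x)=\int p_j\tilde u_j$ for $j<n$. Therefore
$N_j:=\E[\tilde u_n(x)\mid P_{j+1},\dots,P_n]$ satisfies
\[
N_0=\tilde u_n(x),\qquad N_j=c_j\int p_je_\xi\quad(j<n),\qquad N_n=c_ne_\xi(x).
\]
Among functions of $P_{j+1},\dots,P_n$, the best approximation to $N_{j-1}$ in
mean square is $N_j$. We compare it with $c_{j-1}\int q_je_\xi$. Let
$H(q):=-\int q\log q$ and $h_j:=H(p_{j-1})-H(q_j)\ge0$. Lemma~\ref{l.nash} gives
\[
\E|N_{j-1}-N_j|^2\le\E\Bigl|\int(p_{j-1}-q_j)e_\xi\Bigr|^2\le\Lambda M|\xi|^2\,\E h_j .
\]
With $h:=\sum_{j=1}^nh_j$, the orthogonality of martingale increments yields
\begin{equation}\label{e.var}
\E|\tilde u_n(x)-c_ne_\xi(x)|^2\le\Lambda M|\xi|^2\,\E h .
\end{equation}

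\emph{Step 3: The total entropy production.} Convolution does not decrease
entropy, so $h\le H(p_0)-H(q_n)$. Each application of $\sM$ increases the first
moment about $x$ by at most $C\rho$. By Lemma~\ref{l.nash} with $F(y)=|y-x|$,
\[
\int|y-x|\,p_0(y)\,dy\le Cn\rho+\sum_{j=1}^n(\Lambda Mh_j)^{1/2}
\le Cn\rho+(\Lambda Mnh)^{1/2}.
\]
By~\eqref{e.entropy}, $H(q_n)\ge d\log\rho-C$, and $H(p_0)$ is at most $C$ plus $d$
times the logarithm of this moment. Since $\Lambda M\rho^{-2}=\Pi^{1/2}K$, we obtain
\[
e^{h/d}\le Cn+C(\Pi^{1/2}Knh)^{1/2},\quad\text{and hence}\quad h\le C\log(2nK\Pi).
\]
We combine this with~\eqref{e.compare} and~\eqref{e.var} to bound $W(t_n)$, and
use~\eqref{e.diff} for the remaining times. For every $t\ge0$,
\begin{equation}\label{e.Wbound}
W(t)^2\le C\Pi^{1/2}K^{-1}+C\Lambda M|\xi|^2\log\bigl(2K\Pi(1+t/M)\bigr).
\end{equation}

\emph{Step 4: Choice of $K$.} Let $\ell:=1+\log\Pi$ and $\ep:=\delta\ell^{1/2}$. If
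$\ep\ge1$, there is nothing to prove. If $\delta\le\Pi^{-1/2}$, then
Proposition~\ref{p.corr} gives $W^2\le C\Pi^{1/2}\delta^2\le C\delta$. Otherwise,
take $K:=\lceil2\Pi^{1/2}/\ep\rceil\le3\Pi$, so that
$\tau_0/\ep\le M\le3\tau_0/\ep$ by~\eqref{e.G}. The time
$t_*:=\ell/(\lambda|\xi|^2)$ satisfies $t_*/M\le\ell\Pi\delta^{-2}\le\ell\Pi^2$. For
$t\le t_*$, the logarithm in~\eqref{e.Wbound} is therefore at most $C\ell$, and
\[
W(t)^2\le C\ep+C\delta^2\ell/\ep\le C\ep .
\]
For $t\ge t_*$, Proposition~\ref{p.mean} and
$e^{-\mu t_*}\le e^{-\ell}\le\delta$ give
\[
W(t)\le\|u(t_*)\|\le W(t_*)+|m(t_*)|\le C\ep^{1/2}.\qedhere
\]
\end{proof}

\section{Convergence of the coarse-grained matrices}\label{s.cg}

\subsection{Definitions and basic properties}\label{ss.def}

Let $V=I\times U$, with $I$ a bounded interval and $U$ a cube. For $p,q\in\R^d$, set
\[
J(V,p,q):=\sup_u\fint_V\Bigl(-\frac12\nabla u\cdot\bs\nabla u-p\cdot\ba\nabla u
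+q\cdot\nabla u\Bigr),
\]
where the supremum is over all finite-energy solutions of
$\partial_tu=\nabla\cdot\ba\nabla u$ in $V$. Let $J^*$ be the same quantity with
$\ba^t$ in place of $\ba$, taken over solutions of the backward equation. Define
\[
\bA:=\begin{pmatrix}\bs+\bk^t\bs^{-1}\bk&-\bk^t\bs^{-1}\\-\bs^{-1}\bk&\bs^{-1}\end{pmatrix},
\qquad\bR:=\begin{pmatrix}0&\mathrm I_d\\\mathrm I_d&0\end{pmatrix},
\]
and let $\Ahom$ be given by the same formula with $\ahom$ in place of $\ba$. Then
$\Ahom^{-1}=\bR\Ahom\bR$. We use the following facts from \cite[Section~2.2]{Lau},
which build on \cite[Section~2]{ABM}. There is a symmetric, positive definite,
$\F(V)$-measurable matrix $\bA(V)\in\R^{2d\times2d}$ such that
\begin{gather}
J(V,p,q)=\frac12\binom{-p}{q}\cdot\bA(V)\binom{-p}{q}-p\cdot q,\qquad
J^*(V,p,q)=\frac12\binom pq\cdot\bA(V)\binom pq-p\cdot q,\label{e.Jrep}\\
\bA(V)^{-1}\le\bR\bA(V)\bR\quad\text{and}\quad\bA(V)\le\fint_V\bA .\label{e.order}
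\end{gather}
Moreover, $\bA(V)$ is subadditive: it is at most the volume-weighted average of
$\bA(V_j)$ over any finite partition of $V$ into cylinders. If
$\shom_*^{-1}(\cub_n)$ denotes the lower right block of $\E\bA(\cub_n)$, then the
renormalized ellipticity ratio is
\[
\Theta_n:=\min_{\mathbf h\ \mathrm{skew}}\ \max_{p\ne0}\
\frac1{p\cdot\shom_*(\cub_n)p}\binom p{\mathbf hp}\cdot\E\bA(\cub_n)\binom p{\mathbf hp}.
\]
Both $\bA$ and $\Ahom$ are at most
$2\diag(\Lambda\mathrm I_d,\lambda^{-1}\mathrm I_d)$. Consequently
$\Ahom\ge\frac12\diag(\lambda\mathrm I_d,\Lambda^{-1}\mathrm I_d)$, and
\begin{equation}\label{e.B}
0<\bB(V):=\Ahom^{-1/2}\bA(V)\Ahom^{-1/2}\le4\Pi\,\mathrm I_{2d}.
\end{equation}

By a \emph{cube of size $r$} we mean the product of a time interval of length
$r^2/\kappa$ with a spatial cube of side $r$. We write $(F)_Q$ for the average of
$F$ over $Q$. Let
\[
r_*:=(1+\Pi\kappa)^{1/2},\qquad r_V:=\min\{|U|^{1/d},(\kappa|I|)^{1/2}\}.
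\]
Note that $r_*\ge R$, and that all sides of a cube of size $r\ge r_*$ have length
at least $1$. The main estimate of this section is the following.

\begin{proposition}\label{p.J}
For every $p\in\R^d$,
\[
\E J(V,p,\ahom^tp)+\E J^*(V,p,\ahom p)\le C\Pi\,\frac{r_*}{r_V}\,p\cdot\shom p .
\]
\end{proposition}

\subsection{Averages of the flux}

\begin{lemma}\label{l.flux}
If $p\cdot\shom p=1$ and $Q$ is a cube of size $r\ge r_*$, then
$\E|(\bg_p)_Q-\ahom p|^2\le C\Lambda(r_*/r)^2$. The same bound holds for
$(\bg_p^*)_Q-\ahom^tp$.
\end{lemma}

\begin{proof}
By time reversal it suffices to treat $\bg:=\bg_p$. Recall that
$\int_0^1\|\bg\|^2\le\Lambda$.

\emph{Step 1: Averaging in time.} We claim that, for $N\in\N$,
\begin{equation}\label{e.timeavg}
\Bigl\|\sP\int_0^N(\bg-\ahom p)\,dt\Bigr\|^2\le C\Lambda\Pi N .
\end{equation}
Fix a unit vector $\nu$ and let $D_n:=\sP(\E_n-\E_{n-1})\int_0^N\nu\cdot\bg\,dt$.
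The $\sigma$-field $\bigcap_n\F_{\le n}$ is trivial by (P3), so it suffices to
bound $\sum_{n\in\Z}\|D_n\|^2$. For $h\in X$, let $\psi[h]$ be the solution of
\[
-\partial_t\psi=\nabla\cdot\ba^t\bigl(\nabla\psi+\mathbf 1_{(0,N)}(t)\,h\nu\bigr),
\qquad\psi=0\ \text{ for }t\ge N .
\]
The energy estimate gives $\int_\R\|\nabla\psi[e_\omega]\|^2\,dt\le\Pi N$.

Let $r\in(n+1,n+2)$ and $G_n(r):=\int_{n-1}^r\bg\,dt$. As in
Lemma~\ref{l.poincare}, for $t>r$ the operator $\E_n-\E_{n-1}$ annihilates
$\bg(t)-\ba\nabla y(t)$, where $y(t):=S(t,r)\nabla\cdot G_n(r)$. Since
$\frac d{dt}(\psi[h],y)=\mathbf 1_{(0,N)}(h\nu,\ba\nabla y)$, we obtain
\[
\|D_n\|^2=\Bigl(D_n,\int_{(0,N)\cap(n-1,r)}\nu\cdot\bg\,dt\Bigr)
+\bigl(\nabla\psi[D_n](r),G_n(r)\bigr).
\]
Average over $r$ and sum over $n$ in a finite set. The first term is at most
$3\Lambda^{1/2}\|D_n\|$, and it vanishes for all but $N+3$ values of $n$. In the
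second term, translate time by $-n$. By stationarity, $G_n$ becomes $G_0$ for every
$n$, while $D_n$ becomes $\F_{\le0}$-measurable and the map
$h\mapsto\nabla\psi[h]|_{(n+1,n+2)}$ becomes $\F_{\ge1}$-measurable. Thus
Lemma~\ref{l.trace} applies, and
\[
\sum_n\|D_n\|^2\le C\Lambda N
+C\Lambda\sup_\omega\sum_n\int_{n+1}^{n+2}\|\nabla\psi[e_\omega]\|^2\,dt\le C\Lambda\Pi N .
\]
This proves~\eqref{e.timeavg}.

\emph{Step 2: Averaging in space.} Write $Q=I'\times U'$, and let $F\in\HH_0$ be a
component of $\fint_{I'}(\bg-\ahom p)\,dt$. Then $\|F\|^2\le C\Lambda$. The
fractional end intervals of $I'$ contribute at most $C\Lambda$ to the left side
of~\eqref{e.timeavg}, so $\|\sP F\|^2\le C\Lambda\Pi\kappa r^{-2}$. By Jensen's
inequality, $\E|(\sP F)_{U'}|^2$ obeys the same bound.

The remainder is $(1-\sP)F=\nabla\cdot\mathbf f$, where
$\mathbf f:=\nabla\Delta^{-1}(1-\sP)F$ satisfies
$\|\mathbf f\|+\|\nabla\mathbf f\|\le CR\|F\|$. The divergence theorem and the
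trace inequality on unit cells give $\E|((1-\sP)F)_{U'}|^2\le C\Lambda R^2r^{-2}$.
Finally, $R^2+\Pi\kappa\le2r_*^2$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.J}]
By time reversal it suffices to estimate $J$. Let $p\cdot\shom p=1$, so that
$|p|^2\le\lambda^{-1}$ and $|\ahom^tp|^2\le\Lambda$. Optimizing over multiples of
$u$ shows that
\begin{equation}\label{e.Jdual}
J(V,p,\ahom^tp)=\frac12\sup_u
\frac{\bigl(\fint_Vp\cdot(\ba-\ahom)\nabla u\bigr)^2}{\fint_V\nabla u\cdot\bs\nabla u}.
\end{equation}

\emph{Step 1: An interior estimate.} Let $Q\subseteq V$ be a cube of size
$r=2^jr_*$, with $j\in\Z$. Let $\eta\in C_c^\infty(Q)$ satisfy
$|\nabla^k\partial_t^l\eta|\le Cr^{-k}(\kappa r^{-2})^l$ for $k\le2$ and $l\le1$.
We claim that every solution $u$ satisfies
\begin{equation}\label{e.interior}
\Bigl|\fint_Q\eta\,p\cdot(\ba-\ahom)\nabla u\Bigr|\le Y_Q\,\mathcal N,
\qquad\mathcal N:=\|\bs^{1/2}\nabla u\|_{\uL^2(Q)},
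\end{equation}
where $Y_Q$ does not depend on $u$, and $\E Y_Q^2\le C\Pi(1+j_+)^24^{-j_+}$ with
$j_+:=\max\{j,0\}$. For $j\le0$ this follows from
$|p\cdot(\ba-\ahom)\nabla u|\le2\Pi^{1/2}|\bs^{1/2}\nabla u|$.

Let $j>0$, and normalize $(u)_Q=0$. Write $\phi^*:=\phi_p^*$ and
$F:=\bg_p^*-\ahom^tp$. Then
$p\cdot(\ba-\ahom)\nabla u=F\cdot\nabla u-\nabla\phi^*\cdot\ba\nabla u$ and
$\partial_t\phi^*=-\nabla\cdot F$. Integrating $\frac d{dt}\int\eta u\phi^*$ in
time gives
\begin{equation}\label{e.ibp}
\fint_Q\eta\,p\cdot(\ba-\ahom)\nabla u
=\fint_Q\phi^*\bigl(\nabla\eta\cdot\ba\nabla u-u\,\partial_t\eta\bigr)
-\fint_Qu\nabla\eta\cdot F .
\end{equation}
The standard parabolic Poincar\'e inequality, on a cube $Q'$ of size $r'$, reads
\begin{equation}\label{e.pp}
\|u-(u)_{Q'}\|_{\uL^2(Q')}
\le Cr'\bigl(\|\nabla u\|_{\uL^2(Q')}+\kappa^{-1}\|\ba\nabla u\|_{\uL^2(Q')}\bigr)
\le Cr'\lambda^{-1/2}\|\bs^{1/2}\nabla u\|_{\uL^2(Q')} .
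\end{equation}
The first term on the right of~\eqref{e.ibp} is therefore at most
$Cr^{-1}\Lambda^{1/2}\|\phi^*\|_{\uL^2(Q)}\mathcal N$. By~\eqref{e.corr},
$\Lambda\E\|\phi^*\|^2_{\uL^2(Q)}\le CL_1^2\le C\Pi r_*^2$, as required.

For the second term, let $w:=u\nabla\eta$. For $0\le l\le j$, let $w_l$ and $F_l$
be the piecewise averages of $w$ and $F$ over the partition of $Q$ into cubes of
size $2^lr_*$. Then
\[
\fint_Qw\cdot F=\fint_Q(w-w_0)\cdot F+\sum_{l<j}\fint_Q(w_l-w_{l+1})\cdot F_l+w_j\cdot F_j .
\]
By~\eqref{e.pp}, $\|w-w_l\|_{\uL^2(Q)}\le C2^{l-j}\lambda^{-1/2}\mathcal N$ and
$|w_j|\le C\lambda^{-1/2}\mathcal N$. We also have
$\E\|F\|^2_{\uL^2(Q)}\le C\Lambda$, and Lemma~\ref{l.flux} gives
$\E\|F_l\|_{\uL^2(Q)}^2\le C\Lambda4^{-l}$. Each of the $j+2$ terms is thus at most
$\mathcal N$ times a random variable of $L^2(\PP)$ norm at most $C\Pi^{1/2}2^{-j}$.
This proves~\eqref{e.interior}.

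\emph{Step 2: Summation.} Take a Whitney partition of unity $\{\eta_Q\}$ of $V$ for
the distance $|x|+(\kappa|t|)^{1/2}$. The cubes $Q$ have bounded overlap, and their
sizes $2^jr_*$ are comparable to their distances from $\partial V$. Those of size
$r$ have total volume at most $C|V|r/r_V$. By~\eqref{e.Jdual}, \eqref{e.interior}
and the Cauchy--Schwarz inequality,
\[
\E J(V,p,\ahom^tp)\le C\sum_Q\frac{|Q|}{|V|}\,\E Y_Q^2
\le C\Pi\frac{r_*}{r_V}\sum_{j\in\Z}2^j(1+j_+)^24^{-j_+}\le C\Pi\frac{r_*}{r_V}.\qedhere
\]
\end{proof}

\subsection{Proofs of Theorem~\ref{t.cg} and Corollary~\ref{c.dir}}

\begin{proof}[Proof of Theorem~\ref{t.cg}]
We take $C\ge4$ in~\eqref{e.L}. If $3^n\ge L/(4\Pi)$, then $3^n\ge1$ and
$9^n\ge\vartheta$, so that $\mathcal Z_n\subseteq\Z^{1+d}$. We consider only such $n$.

\emph{Step 1: The means.} Let $p_1,\dots,p_d$ be orthonormal with respect to
$\shom$. A direct computation shows that the $2d$ vectors $(-p_j,\ahom^tp_j)$ and
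$(p_j,\ahom p_j)$ are orthogonal with respect to $\Ahom$, with squared length $2$.
By~\eqref{e.Jrep},
\[
\tr(\bB(V)-\mathrm I_{2d})=\sum_{j=1}^d\bigl(J(V,p_j,\ahom^tp_j)+J^*(V,p_j,\ahom p_j)\bigr).
\]
Proposition~\ref{p.J} therefore gives
$\E\tr(\bB(\cub_n)-\mathrm I_{2d})\le L3^{-n}$.

By~\eqref{e.order} and $\bR\Ahom\bR=\Ahom^{-1}$, we have $\tr\bB^{-1}\le\tr\bB$.
Hence $\E\tr(\bB+\bB^{-1}-2\mathrm I_{2d})(\cub_n)\to0$. In view of~\eqref{e.B},
this implies $\E\bB(\cub_n)\to\mathrm I_{2d}$. The sequence $\E\bB(\cub_n)$ is
nonincreasing, by subadditivity and (P1), so $\E\bB(\cub_n)\ge\mathrm I_{2d}$. The
trace bound now gives
\begin{equation}\label{e.EB}
\mathrm I_{2d}\le\E\bB(\cub_n)\le(1+L3^{-n})\mathrm I_{2d}.
\end{equation}
Choosing $\mathbf h=\ahom-\shom$ in the definition of $\Theta_n$, we obtain
$\Theta_n\le(1+L3^{-n})^2$. This proves~\eqref{e.means}.

\emph{Step 2: Concentration.} Let $D:=2$ in general, and let $D:=4$ if $d\ge2$ and
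$\ba$ has unit range of dependence in space. We claim that, for $\ep>0$, $k\in\Z$
and $z\in\mathcal Z_k$,
\begin{equation}\label{e.conc}
\PP\bigl[|\bB(z+\cub_k)|>1+\ep\bigr]
\le C\exp\Bigl(-c\,\ep^{D+2}\bigl(3^k/(\Pi L)\bigr)^D\Bigr).
\end{equation}
By~\eqref{e.B} we may assume that $\ep\le4\Pi$. Let $n$ be the least integer with
$3^n\ge2L/\ep$. If $n>k$, the quantity in the exponential is bounded and the claim
is trivial. If $n\le k$, then $\bB(z+\cub_k)$ is at most the average of
$\bB(z'+\cub_n)$ over its subcubes. By~\eqref{e.EB}, the mean of this average is at
most $(1+\ep/2)\mathrm I_{2d}$.

Group the subcubes into $9^{k-n}$ time slabs. The averages over slabs of the same
parity are independent. Under the additional assumption, the $3^{(d+2)(k-n)}$
subcubes themselves split into $2^{d+1}$ independent families. In either case,
Hoeffding's inequality, applied to each matrix entry, bounds the probability by
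$C\exp(-c\ep^2\Pi^{-2}3^{D(k-n)})$. This implies~\eqref{e.conc}.

\emph{Step 3: The minimal scale.} Suppose that $y:=3^m/(\Pi L)\ge1$. Call $m$
\emph{bad} if $|\bB(z+\cub_k)|>1+3^{\frac34(m-k)}y^{-1/3}$ for some $k\le m$ and
$z\in\mathcal Z_k\cap\cub_m$. Let $\alpha:=(2D-2)/3$, which equals $2/3$ or $2$.
By~\eqref{e.conc},
\[
\PP[m\text{ is bad}]\le C\sum_{k\le m}3^{(d+2)(m-k)}\exp\bigl(-c\,3^{(m-k)/2}y^\alpha\bigr)
\le C\exp(-cy^\alpha).
\]
Let $\X$ be the supremum of $\Pi L$ and the numbers $3^{m+1}$ with $m$ bad.
Then~\eqref{e.quenched} holds, and summing over $m$ gives the tail bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c.dir}]
All norms are in $\uL^2(\cub_m)$. The difference $w:=u-\bar u$ vanishes on the
parabolic boundary and solves
$\partial_tw-\nabla\cdot\shom\nabla w=\nabla\cdot(\ba-\ahom)\nabla u$. Let $\psi$
solve $-\partial_t\psi-\nabla\cdot\shom\nabla\psi=w$ with zero lateral and final
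data. Then
\[
\|w\|^2=-\fint_{\cub_m}\nabla\psi\cdot(\ba-\ahom)\nabla u .
\]
The energy estimate, and the $H^2$ estimate in convex domains
\cite[Chapter~3]{Grisvard} applied after a linear change of variables, give
\[
\|\shom^{1/2}\nabla\psi\|\le C3^m\lambda^{-1/2}\|w\|,\qquad
\|\partial_t\psi\|+\lambda\|\nabla^2\psi\|\le C\|w\| .
\]
Let $\mathbf p$ be the piecewise average of $\nabla\psi$ over the subcubes
$z+\cub_k$. The parabolic Poincar\'e inequality, applied to
$\partial_t\nabla\psi=\nabla\partial_t\psi$, gives
$\|\nabla\psi-\mathbf p\|\le C3^k\lambda^{-1}\|w\|$.

Write $y:=\X3^{-m}$. By~\eqref{e.quenched} and~\eqref{e.Jrep},
$J(z+\cub_k,p,\ahom^tp)\le3^{\frac34(m-k)}y^{1/3}p\cdot\shom p$. We
use~\eqref{e.Jdual} in each subcube for the term containing $\mathbf p$, and
$|(\ba-\ahom)\nabla u|\le2\Lambda|\nabla u|$ for the rest, to obtain
\[
3^{-m}\|w\|\le C\Bigl(3^{\frac38(m-k)}y^{1/6}+\Pi\,3^{k-m}\Bigr)
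\lambda^{-1/2}\|\bs^{1/2}\nabla u\| .
\]
Choose $k\le m$ with $3^{k-m}$ comparable to $y^{1/9}$.
\end{proof}

\section{Lower bounds}\label{s.lower}

The first example below is the classical shear flow of Taylor
dispersion~\cite{Taylor}. The second is a lattice of discs which travel rigidly
with the flow. The position of the lattice is resampled twice per unit time, but a
particle inside a disc stays there until molecular diffusion lets it out.

\begin{proof}[Proof of Theorem~\ref{t.lower}]
We take $\bs=\lambda\mathrm I_d$ and $\bk_{21}=-\bk_{12}=\psi(t,x_1,x_2)$, with the
other entries of $\bk$ equal to zero. If $|\psi|\le\kappa/2$ and $\Pi\ge2$, then
(P2) holds. The equation is $\partial_tu=\lambda\Delta u+b\cdot\nabla u$, with
$b=(\partial_2\psi,-\partial_1\psi,0,\dots,0)$. If $\mathbf E$ denotes expectation
over a Brownian motion $B$, then
\[
u^\xi(t,x)=\mathbf E\,e^{i\xi\cdot X_t},\qquad
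dX_r=b(t-r,X_r)\,dr+\sqrt{2\lambda}\,dB_r,\quad X_0=x .
\]

\emph{Step 1: The fields.} If $\kappa\le1$, let $\psi:=c\kappa\chi(x_2)$, where
$\chi$ is smooth and $1$-periodic with $\chi(y)=y$ for $|y|\le1/4$. Set
$\varrho:=1$ and $\upsilon:=c\kappa$. Then $b=(\upsilon,0,\dots,0)$ in the strips
$\operatorname{dist}(x_2,\Z)\le1/4$.

If $\kappa>1$, let $(U_n)_{n\in\Z}$ be independent and uniform on $\R^2/\Z^2$. Let
$Z_n\in[1,2)\times[0,1)$ be the representative of $U_n-U_{n+1}$. On the interval
$[\frac n2,\frac{n+1}2]$ define $Y(t):=U_n-(2t-n)Z_n$, which is a continuous path
in $\R^2/\Z^2$. Fix a smooth cutoff $\chi$, supported in $(-\frac12,\frac12)^2$ and
equal to $1$ on the disc of radius $1/4$. For $Z\in\R^2$, let $\Psi_Z$ be the
$\Z^2$-periodic extension of $2\chi(y)(Z^1y_2-Z^2y_1)$, where $Z=(Z^1,Z^2)$. With
$\varrho:=c\kappa^{1/2}$ and $\upsilon:=2\varrho$, define
\[
\psi(t,x):=\varrho^2\,\Psi_{Z_n}\bigl((x_1,x_2)/\varrho-Y(t)\bigr)
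\qquad\text{for }t\in\bigl[\tfrac n2,\tfrac{n+1}2\bigr).
\]
Then $|\psi|\le\kappa/2$ if $c$ is small. The law is invariant under time shifts by
$1/2$. It is also invariant under all translations in space, since adding a
constant to every $U_n$ preserves their joint law and does not change the $Z_n$. On
$[\frac n2,\frac{n+1}2)$ the field depends only on $(U_n,U_{n+1})$, which gives
(P3). In the discs of radius $\varrho/4$ centered at $\varrho(Y(t)+\Z^2)$, we have
$(b_1,b_2)=2\varrho Z_n=-\varrho Y'(t)$, and so $b_1\ge\upsilon$.

In both cases $|b|\le C\upsilon$, the speed $\upsilon$ is comparable to
$\kappa/\varrho$, and $\varrho\,\Pi^{1/2}$ is comparable to $L_0$.

\emph{Step 2: Trapping.} Let $t:=\ep\varrho^2/\lambda$, where $\ep(d)>0$ is small.
Then $\upsilon t$ is comparable to $\ep\varrho\,\Pi^{1/2}$, and thus to $\ep L_0$.
Suppose that $x$ lies within distance $\varrho/8$ of the center line of a strip or,
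in the second case, of the center of a disc at time $t$. The set of such
$x\in[0,1)^d$ has expected measure at least $c$.

While $X_r$ remains in that strip or disc, its position relative to the center
changes only through the Brownian term. By Doob's inequality, it remains there for
all $r\le t$ with probability at least $1-C\ep$. On this event
$\mathcal D:=\int_0^tb_1(t-r,X_r)\,dr\ge\upsilon t$, and in any case
$|\mathcal D|\le C\upsilon t$. Let $\xi=(\theta,0,\dots,0)$ with
$0<\theta\le1/L_0$, so that $|\theta\mathcal D|\le1$ for small $\ep$. Then
\[
\operatorname{Im}\bigl(e_{-\xi}u^\xi\bigr)(t,x)
\ge\mathbf E\sin(\theta\mathcal D)-\theta\sqrt{2\lambda t}
\ge\theta\Bigl(\bigl(\tfrac12-C\ep\bigr)\upsilon t-\sqrt{2\ep}\,\varrho\Bigr)\ge c\,\theta L_0,
\]
if we first fix $\ep$ small and then take $\Pi$ large. The homogenized solution is
a real multiple of $e_\xi$. Hence
$\|u^\xi(t)-e^{-t\xi\cdot\shom\xi}e_\xi\|\ge cL_0\theta$, and the left side is
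continuous in $\xi$. The theorem follows from~\eqref{e.bloch}, with $\hat f$ real,
even and concentrated near $\pm(1/(2r),0,\dots,0)$.
\end{proof}

\begin{remark}\label{r.space}
For every $\kappa$, the shear flow has unit range of dependence in both space and
time, and the same proof gives it a length scale of at least $c\Pi^{1/2}$. The
deterministic $1$-periodic field which equals $\Lambda\mathrm I_d$ for
$0<t<\frac12$ and $\lambda\mathrm I_d$ for $\frac12<t<1$ also belongs to this class.
For $\Pi\ge2$, it has an error of order one at $|\xi|=\Lambda^{-1/2}$ and
$t=\frac12$. The worst-case length scale in this smaller class is therefore at
least $c(\Pi^{1/2}+\Pi^{1/2}\sqrt\lambda)$. In particular, the coefficient of
$\sqrt\lambda$ in any upper bound must grow with the contrast. This is consistent
with \cite[Corollary~1.2]{Lau}, where~\eqref{e.lau} is raised to a power.
\end{remark}

\appendix
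\section{Functional inequalities}\label{a.ineq}

In the first lemma, $G$, $\rho$ and $\sM$ are as in Section~\ref{s.cauchy}.

\begin{lemma}[Cost of a gap]\label{l.gap}
Let $u(t)\in\HH_\xi$ solve $\partial_tu=\nabla\cdot\ba\nabla u$ for
$t\in(r,r+G)$, and let $\tilde u\in\HH_\xi$. Then
\[
\|u(r+G)-\sM\tilde u\|^2\le\|u(r)-\tilde u\|^2
+C\Pi^{1/2}\int_r^{r+G}\|\bs^{1/2}\nabla u\|^2\,dt .
\]
\end{lemma}

\begin{proof}
We argue pointwise in the spectral representation. Let $y(t)$, $g(t)$ and
$\tilde y$ be the components of $u$, $\ba\nabla u$ and $\tilde u$ at a point with
frequency $\omega$, so that $|y'|\le|\omega||g|$. We may assume that $\omega\neq0$,
since otherwise $y$ is constant and $\sM$ acts as the identity. Put
\[
\sigma:=\min\{1,\rho^2|\omega|^2\},\qquad
\mathcal Q:=\int_r^{r+G}\bigl(\kappa|\omega|^2|y|^2+\kappa^{-1}|g|^2\bigr)\,dt .
\]
Since $\zeta$ is an even Schwartz probability density, the symbol $b$ of $\sM$ is
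real and satisfies $|1-b|\le C\sigma$ and $1-b^2\ge c\sigma$. For every
$t\in[r,r+G]$,
\[
|y(t)|^2\le\frac1G\int_r^{r+G}|y|^2+2\int_r^{r+G}|\omega||y||g|
\le\bigl(\rho^{-2}|\omega|^{-2}+1\bigr)\mathcal Q\le2\sigma^{-1}\mathcal Q .
\]
We also have $|y(r+G)-y(r)|^2\le\rho^2|\omega|^2\mathcal Q$. Together these show
that $z:=y(r+G)-by(r)$ satisfies $|z|^2\le C\sigma\mathcal Q$. By the
Cauchy--Schwarz inequality,
\[
|y(r+G)-b\tilde y|^2=|b(y(r)-\tilde y)+z|^2
\le|y(r)-\tilde y|^2+\frac{|z|^2}{1-b^2}\le|y(r)-\tilde y|^2+C\mathcal Q .
\]
Integrate over the spectrum, and use~\eqref{e.ell} together with
$\kappa/\lambda=\Lambda/\kappa=\Pi^{1/2}$.
\end{proof}

Let $q$ be a bounded probability density with finite first moment. Its entropy
$H(q)=-\int q\log q$ does not decrease under convolution with a probability
density, by concavity. For every $x\in\R^d$,
\begin{equation}\label{e.entropy}
-\log\|q\|_{L^\infty}\le H(q)\le d\log\int|y-x|\,q(y)\,dy+C .
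\end{equation}
The upper bound follows by comparing $q$ with an exponential density.

\begin{lemma}[Nash's entropy inequality]\label{l.nash}
Let $q$ be as above, and let $p:=S^*(t,r)q$. Then $H(p)\ge H(q)$, and every
Lipschitz function $F:\R^d\to\mathbb C$ satisfies
\[
\Bigl|\int F\,(p-q)\Bigr|^2\le\Lambda(t-r)\,\|\nabla F\|_{L^\infty}^2\bigl(H(p)-H(q)\bigr).
\]
\end{lemma}

\begin{proof}
Let $w(r'):=S^*(t,r')q$ for $r\le r'\le t$. Test the backward equation with
$\log(1+w/\ep)$ and let $\ep\to0$, using conservation of mass. The skew-symmetric
part drops out, and we obtain
\[
H(p)-H(q)=\int_r^t\!\!\int\frac{|\bs^{1/2}\nabla w|^2}{w}\,.
\]
On the other hand, by the equation and~\eqref{e.ell},
\[
\Bigl|\int F(p-q)\Bigr|=\Bigl|\int_r^t\!\!\int\nabla F\cdot\ba^t\nabla w\Bigr|
\le\Lambda^{1/2}\|\nabla F\|_{L^\infty}\int_r^t\!\!\int|\bs^{1/2}\nabla w| .
\]
We conclude by the Cauchy--Schwarz inequality, since $\int_r^t\!\int w=t-r$.
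\end{proof}

\end{document}
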